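\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{FL}{Fujiki--Lieberman Theorem}
\theoremstyle{definition}
\newtheorem{Example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\liep}{\mathfrak{p}}
\newcommand{\lia}{\mathfrak{a}}
\newcommand{\mup}{\mu_\liep}
\newcommand{\mub}{\mu_\lia^\beta}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title{On the stabilizer of a smooth submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
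Let a complex linear algebraic group act meromorphically on a compact K\"ahler manifold $Z$, for instance on a projective space. Using the gradient map, we prove that a closed smooth real submanifold of $Z$ which is stable under an arbitrary subgroup $\Gamma$ is stable under the identity component of the real Zariski closure of $\Gamma$. As a consequence, the automorphisms of $Z$ that preserve a K\"ahler class and a closed smooth submanifold form a group with finitely many components.
\end{abstract}

\maketitle

\section{Introduction}

Let $(Z,\om)$ be a compact connected K\"ahler manifold with a Hamiltonian action of a compact connected Lie group $U$ by holomorphic isometries. The theory of the gradient map \cite{HS,HSS} studies a real submanifold $X\subset Z$ together with a \emph{compatible} subgroup of $U^\C$ preserving it (see section \ref{background}). When $X$ is merely smooth, there is no apparent reason for its symmetries to form a group of this kind. Its stabilizer might be an infinite discrete group, or a Lie subgroup far from any algebraic one. We show that this never happens if $X$ is \emph{closed}, by which we mean compact, without boundary and of constant dimension.

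Regard $U^\C$ as a real algebraic group. For a subgroup $\Gamma$, let $\hG$ be its real Zariski closure and $\hG^0$ the identity component of $\hG$ in the usual topology. Our main result reads as follows.

\begin{teo}\label{main-0}
For every subgroup $\Gamma\subset U^\C$ there is an integer $r$ such that every $\Gamma$-stable closed $C^r$ submanifold of $Z$ is stable under $\hG^0$. In particular, the stabilizer of a closed $C^\infty$ submanifold of $Z$ has finite index in a real algebraic group.
\end{teo}

No assumption is made on $\Gamma$, on its Zariski closure, or on its dynamics on the submanifold. As far as we know, the statement is new already for submanifolds of $\PP^n(\R)$ and their groups of projective transformations. It fails for submanifolds with boundary, and $r$ cannot be chosen independently of $\Gamma$ (Example \ref{sharp}).

The theorem holds for any meromorphic action of a linear algebraic group. From this we deduce that \emph{on any compact K\"ahler manifold, the automorphisms preserving a K\"ahler class and a closed smooth real submanifold form a group with finitely many components} (Theorem \ref{finite}). For complex submanifolds this goes back to Fujiki \cite{Fujiki} and Lieberman \cite{Lieberman}. Their method rests on the compactness of cycle spaces, which is not available for real submanifolds.

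It also follows that a smooth orbit closure of any group of projective transformations is semi-algebraic, and that smooth equivariant maps and smooth quotients are equivariant for $\hG^0$ (Corollaries \ref{orbit}, \ref{maps} and \ref{factor}). If $\hG$ is reductive, the group $\Gamma\hG^0$ is compatible after a change of the maximal compact subgroup, and of $\om$ in its class. Thus the theorem of Biliotti, Ghigi and Heinzner \cite{BGH}, that the image under the gradient map depends only on $[\om]$, applies to closed submanifolds which are only assumed stable under a Zariski dense subgroup (Corollary \ref{gradient}).

The closest earlier results concern limit sets of special discrete groups. A divisible convex domain with $C^2$ boundary is an ellipsoid \cite{Benzecri,Benoist}, and a Hitchin representation with $C^\infty$ limit curve is Fuchsian \cite{PS}. Theorems on the non-smoothness of limit sets of Zariski dense subgroups of semisimple groups are proved in \cite{AZimmer,ELO,COZ}. Several of these results need less regularity than ours, but they treat neither arbitrary groups nor arbitrary stable submanifolds. Statements of the same shape as Theorem \ref{main-0} are known for other objects: stabilizers of probability measures on projective space are algebraic \cite[\S 3.2]{RZimmer}, and Gromov \cite{Gromov} proved finiteness theorems for isometry groups of real analytic rigid structures.

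The main case of the proof is that of a single element with nontrivial hyperbolic and unipotent parts. We use two classical devices: the comparison of Taylor coefficients at a fixed point, as in \cite{Sternberg} and in several of the papers above, and Hadamard's graph transform \cite{HPS}. Local arguments alone cannot suffice, as the example with boundary shows. The global ingredients are that a unipotent orbit has the same limit at $+\infty$ and at $-\infty$, and an induction on the critical values of a component of the gradient map.

\section{Background}\label{background}

We use the following facts on real linear algebraic groups, see \cite{Borel} and \cite[Ch.~3]{RZimmer}. Such a group has finitely many components, and its compact subgroups are algebraic. A normal algebraic subgroup is the kernel of an algebraic representation. A subalgebra spanned by Lie algebras of algebraic subgroups is the Lie algebra of an algebraic subgroup \cite[7.7]{Borel}. A subgroup $\Gamma$ is \emph{almost algebraic} if it contains $\hG^0$. The image of an almost algebraic group under an algebraic homomorphism is almost algebraic, and in particular closed.

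Let $Z$ be a compact connected K\"ahler manifold. A holomorphic action of a connected complex linear algebraic group $L$ on $Z$ is \emph{meromorphic} if the action map extends to a meromorphic map $\overline L\times Z\dashrightarrow Z$, where $\overline L$ is a projective compactification of $L$. This property is preserved by products and by composition with algebraic homomorphisms $L'\to L$.

\begin{FL}
\textnormal{(See \cite{Fujiki,Lieberman}.)} The identity component $\Aut^0(Z)$ has finite index in the group of automorphisms preserving a given K\"ahler class. Let $L(Z)$ be the identity component of the kernel of the action of $\Aut^0(Z)$ on the Albanese torus. Then $L(Z)$ is a linear algebraic group acting meromorphically on $Z$, and $\Aut^0(Z)/L(Z)$ is a compact complex torus.
\end{FL}

\begin{Example}\label{mero}
(1) Algebraic actions on projective manifolds are meromorphic. (2) If $U$ is as in the introduction, the action of $U^\C$ is meromorphic. Indeed, every maximal torus of $U$ has a fixed point, so $U^\C$ maps to $L(Z)$. A holomorphic homomorphism from a reductive group to a linear algebraic group is algebraic.
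\end{Example}

For $U$ as above, a closed subgroup $G\subset U^\C$ is \emph{compatible} if $G=(G\cap U)\exp\liep$, where $\liep=\mathfrak g\cap i\mathfrak u$. Projecting the momentum map gives the \emph{gradient map} $\mup:Z\to\liep$. For $\beta\in\liep$, the gradient of its component $\mup^\beta$ is the fundamental vector field $\beta_Z$, see \cite{HS}.

From now on $L$ acts meromorphically on $Z$, and $S$ is a compact Lie group acting by holomorphic transformations that commute with $L$. We regard
\[
\GG:=L\times S
\]
as a real linear algebraic group. The factor $S$ is needed only for Theorem \ref{finite}.

Every $g\in\GG$ has a real Jordan decomposition $g=kau$ into commuting factors. The closure $M$ of the group generated by $k$ is compact, the element $a=\exp\beta\in L$ is diagonalizable with positive eigenvalues, and $u\in L$ is unipotent. We write $a^t=\exp (t\beta)$ and $u^t=\exp(t\log u)$.

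The complex Zariski closure $A^c$ of $\{a^t: t\in \R\}$ in $L$ is an algebraic torus. Let $T$ be its maximal compact subgroup and set $\lia:=i\mathfrak t$, $A:=\exp\lia$. Then $\beta\in\lia$, the characters of $A^c$ are positive on $A$, and
\begin{equation}\label{char}
\text{a character $\chi$ of $A^c$ with $\chi(a)=1$ is trivial.}
\end{equation}
The groups $M$, $A$ and $u^\R$ are almost algebraic and commute with one another. Their product is therefore almost algebraic, and it contains $g$. So if $C_g$ denotes the real Zariski closure of the group generated by $g$, then
\begin{equation}\label{cyclic}
C_g^0\subset M\cdot A\cdot u^\R .
\end{equation}

Finally we recall the behaviour of the flow $a^t$. By meromorphy every subgroup $\C^*\subset A^c$ has a fixed point. Hence the action of $T$ is Hamiltonian for any $T$-invariant K\"ahler form \cite{Frankel}. We fix such a form and denote its distance by $d$. Then $a^t$ is the gradient flow of $\mub$. By \eqref{char} the group $\exp(i\R\beta)$ is dense in $T$, so the critical set of $\mub$ is the compact submanifold
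\[
F:=Z^T=Z^{A^c}.
\]
In particular $\mub$ takes finitely many values on $F$.

Each $y\in F$ has a $T$-equivariant holomorphic chart onto a ball around $0$ in $T_yZ$, which we call a \emph{linear chart}. In it the vector fields coming from $A^c$ are linear. The operator $\alpha:=Da(y)$ is symmetric and positive definite. By \eqref{char} its eigenspaces are the weight spaces of $A^c$, so every $\alpha$-stable real subspace is $A$-stable.

As for any Morse--Bott function, the limits $\pi^\pm(z):=\lim_{t\to\pm\infty}a^tz$ exist and lie in $F$, and
\begin{equation}\label{increase}
\mub(\pi^-(z))<\mub(\pi^+(z))\qquad\text{for } z\notin F.
\end{equation}
Only finitely many weights occur along $F$. So the linear charts give a constant $c>0$, independent of $z$, such that for each $z\in Z$
\begin{equation}\label{rate}
d(a^tz,\pi^+(z))=O(e^{-ct})\qquad (t\to+\infty).
\end{equation}

\section{Proof of Theorem \ref{main-0}}

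Up to Proposition \ref{one} we fix $g=kau\in\GG$ and set $b:=ku$. The letter $C$ denotes constants independent of $n$.

\begin{lemma}\label{unip}
For every $z\in Z$ the map $t\mapsto u^tz$ extends holomorphically from $\C$ to $\PP^1$. There is an integer $N\geq1$ such that, in a fixed finite atlas, the derivatives of order $j$ of $b^n$ are $O(|n|^{jN})$ as $|n|\to\infty$, uniformly on $Z$.
\end{lemma}

\begin{proof}
Resolve the indeterminacy of the meromorphic map $(t,z)\mapsto u^tz$. This gives a compact complex manifold $W$, a modification $p:W\to\PP^1\times Z$ which is an isomorphism over $\C\times Z$, and a holomorphic map $f:W\to Z$ with $u^tz=f(p^{-1}(t,z))$. The curve $\PP^1\times\{z\}$ lifts to $W$, which proves the first assertion.

The Jacobian of $p$ vanishes only over $t=\infty$. By the Nullstellensatz and compactness, its modulus is at least $C^{-1}|t|^{-N}$ for some $N\geq 1$ and all $|t|\geq1$. Hence $\|Du^t\|\leq C|t|^N$. Since $M$ is compact, $b^n$ has Lipschitz constant $O(|n|^N)$. So it maps every ball of radius $C^{-1}|n|^{-N}$ into a chart, and Cauchy's estimates bound the higher derivatives.
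\end{proof}

For subspaces $E_1,E_2$ of the same dimension in a Euclidean space $V$, set
\[
d(E_1,E_2):=\sup\{d(v,E_2):v\in E_1,\ |v|\leq1\}.
\]
This is a distance on the Grassmannian. An invertible linear map $R$ multiplies it by at most $\|R\|\,\|R^{-1}\|$. Given a symmetric positive definite operator $\alpha$ on $V$, put
\[
\tau_\alpha(E):=\log\frac{|\alpha\xi|}{|\xi|},\qquad 0\neq\xi\in\textstyle\bigwedge^{\dim E}E .
\]
If $\alpha E=E$, then $\tau_\alpha(E)=\log\det(\alpha|_E)$.

\begin{lemma}\label{grass}
We have $\tau_\alpha(\alpha E)\geq\tau_\alpha(E)$, with equality only if $\alpha E=E$. As $n\to+\infty$, the subspaces $\alpha^{\pm n}E$ converge exponentially fast to $\alpha$-stable subspaces $E^\pm$.
\end{lemma}

\begin{proof}
We have $|\alpha\xi|^2=\langle\alpha^2\xi,\xi\rangle\leq|\alpha^2\xi|\,|\xi|$. Equality holds only if $\xi$ is an eigenvector of $\alpha^2$, hence of $\alpha$. For the second assertion expand $\xi$ in eigenvectors.
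\end{proof}

Let $\Lambda\geq1$ be a Lipschitz constant for $g^{-1}$. Choose an integer $r=r(g)$ with
\begin{equation}\label{defr}
r\geq4N+4,\qquad rc>\log\Lambda .
\end{equation}
Let $X\subset Z$ be a nonempty closed $C^r$ submanifold with $gX=X$. There is a $C^r$ map $\Phi$ from $Z$ to a Euclidean space such that $X=\Phi^{-1}(0)$ and $\ker D\Phi(x)=T_xX$ for $x\in X$. Indeed, take as components of $\Phi$ local defining functions multiplied by a partition of unity, using the constant $1$ away from $X$. By compactness, $|\Phi|$ and $d(\cdot,X)$ are bounded by constant multiples of each other.

The next lemma transfers information from the future to the past.

\begin{lemma}\label{flat}
If $z\in Z$ and $d(b^nz,X)=O(n^{-r})$ as $n\to+\infty$, then $d(\theta u^tz,X)=O(|t|^{-r})$ both as $t\to+\infty$ and as $t\to-\infty$, uniformly in $\theta\in M$.
\end{lemma}

\begin{proof}
By Lemma \ref{unip}, the map $\varphi(\theta,s):=\Phi(\theta u^{1/s}z)$ is of class $C^r$ on $M\times[-1,1]$. So
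\[
\varphi(\theta,s)=\sum_{j<r}\varphi_j(\theta)s^j+O(|s|^r)
\]
uniformly in $\theta$, with continuous coefficients $\varphi_j$. Suppose they do not all vanish identically, and let $\varphi_j$ be the first that does not. From $\varphi(k^n,1/n)=O(n^{-r})$ we get $\varphi_j(k^n)\to0$. Every tail of the sequence $(k^n)$ is dense in $M$, so $\varphi_j=0$, a contradiction.
\end{proof}

For $n\in\mathbb Z$ set
\[
X_n:=b^nX=a^{-n}X,\qquad \Phi_n:=\Phi\circ b^{-n}.
\]
We will compare the two descriptions of $X_n$. The first shows that its geometry is polynomially bounded. Fix $y\in F$ and a ball $B$ around $y=0$, relatively compact in a linear chart. By Lemma \ref{unip}, for $n\neq0$, $1\leq j\leq r$, $z\in X_n\cap B$ and every vector $v$,
\begin{equation}\label{Phin}
\|D^j\Phi_n\|_{B}\leq C|n|^{jN},\qquad d(v,T_zX_n)\leq C|n|^{N}\,|D\Phi_n(z)v| .
\end{equation}
Taylor's formula for $\Phi_n$ and for $D\Phi_n$ then gives, for $z,w\in X_n\cap B$,
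\begin{equation}\label{curv}
\begin{aligned}
d(w-z,T_zX_n)&\leq C|n|^{3N}|w-z|^2,\\
d(T_wX_n,T_zX_n)&\leq C|n|^{3N}|w-z| .
\end{aligned}
\end{equation}

\begin{lemma}\label{jets}
If $y\in X\cap F$ and $h\in A$, then $X$ and $hX$ have the same $r$-jet at $y$.
\end{lemma}

\begin{proof}
We first show that $E:=T_yX$ is stable under $\alpha=Da(y)$. The points $b^ny=g^ny$ lie in $X\cap F$, and
\[
T_{b^ny}X=Db^n(\alpha^nE).
\]
Let $y_\infty$ be the value of $u^ty$ at $t=\infty$, and choose $n_j\to+\infty$ with $k^{n_j}\to1$. Then both sequences $b^{\pm n_j}y$ tend to $y_\infty$, so $y_\infty\in X\cap F$. By Lemmas \ref{unip} and \ref{grass}, as $n\to+\infty$,
\[
d\bigl(Db^{\pm n}(\alpha^{\pm n}E),\,Db^{\pm n}(E^\pm)\bigr)\leq Cn^{2N}d(\alpha^{\pm n}E,E^\pm)\longrightarrow0 .
\]
Hence $Db^{\pm n_j}(E^\pm)\to T_{y_\infty}X$ for both signs.

The functions $\tau_{Da(z)}$, $z\in F$, define a continuous function $\tau$ on the Grassmann bundle of $TZ|_F$. Since $b$ commutes with $a$ and $E^\pm$ is $\alpha$-stable,
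\[
\tau(Db^nE^\pm)=\log\det(\alpha|_{E^\pm})=\tau(E^\pm)
\]
for all $n$. Thus $\tau(E^-)=\tau(T_{y_\infty}X)=\tau(E^+)$. The sequence $\tau(\alpha^nE)$, $n\in\mathbb Z$, is nondecreasing with limits $\tau(E^\pm)$, so it is constant. By Lemma \ref{grass}, $\alpha E=E$.

It follows that $E$ and $E^\perp$ are $A$-stable. In a linear chart, the germ of $X$ at $y$ is the graph of a $C^r$ germ $\psi:E\to E^\perp$ with $\psi(0)=0$ and $D\psi(0)=0$. The germ of $hX$ is the graph of $h\psi h^{-1}$. In particular the germ of $X_n$ is the graph of $\psi_n:=\alpha^{-n}\psi\alpha^n$.

For $2\leq j\leq r$, differentiate the identity $\Phi_n(v+\psi_n(v))=0$ exactly $j$ times at $0$. This expresses $D\Phi_n(0)\circ D^j\psi_n(0)$ as a universal polynomial in the derivatives of $\Phi_n$ and the lower derivatives of $\psi_n$. By \eqref{Phin} and induction on $j$, the sequence $D^j\psi_n(0)$, $n\in\mathbb Z$, grows at most polynomially in $|n|$.

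This sequence is the orbit of $D^j\psi(0)$ under the powers of $a$ in $\operatorname{Sym}^jE^*\otimes E^\perp$. On this space $A$ acts diagonally, by restrictions of characters of $A^c$. So only characters with $\chi(a)=1$ occur in $D^j\psi(0)$. By \eqref{char}, $D^j\psi(0)$ is fixed by $A$.
\end{proof}

\begin{lemma}\label{forward}
If $x\in X$ and $\pi^+(x)\in X$, then $A\cdot x\subset X$.
\end{lemma}

\begin{proof}
Fix $h\in A$. By Lemma \ref{jets}, the $C^r$ map $\Phi\circ h|_X$ has vanishing $r$-jet at each point of $X\cap F$. By Taylor's formula and compactness,
\[
d(hw,X)\leq C\,d(w,X\cap F)^r\qquad\text{for all } w\in X .
\]
Set $y:=\pi^+(x)$. Then $g^ny\in X\cap F$, and $d(g^nx,g^ny)\leq Cn^Ne^{-cn}$ by \eqref{rate} and Lemma \ref{unip}. Since $g$ commutes with $h$,
\[
d(hx,X)\leq\Lambda^n\,d(hg^nx,X)\leq C\Lambda^nn^{rN}e^{-rcn}.
\]
By \eqref{defr} the right hand side tends to $0$ as $n\to+\infty$.
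\end{proof}

It remains to prove that $\pi^+(X)\subset X$. For this we introduce the set
\[
Y:=\{y\in F:\ d(b^ny,X)=O(n^{-r})\text{ as } n\to+\infty\}.
\]
If $x\in X$, then $d(b^n\pi^+(x),g^nx)=O(n^Ne^{-cn})$. Hence
\begin{equation}\label{plus}
\pi^+(X)\subset Y .
\end{equation}
The central step is that the points of $Y$ are also \emph{backward} limits.

\begin{lemma}\label{shadow}
$Y\subset\pi^-(X)$.
\end{lemma}

\begin{proof}
Let $y\in Y$. We work in a linear chart at $y$, and put $V:=T_yZ$ and $\ell:=\alpha^{-1}$. Let $V'$ be the sum of the eigenspaces of $\ell$ with eigenvalue less than $1$, let $V''$ be its orthogonal complement, and write $v=v'+v''$ accordingly. Fix $0\leq\lambda<1\leq\kappa$ such that
\[
|\ell v'|\leq\lambda|v'|,\qquad|\ell v''|\geq|v''|,\qquad|\ell v|\leq\kappa|v| .
\]
Fix $\eps>0$ with $\lambda+6\kappa\eps<1$, and set
\[
\rho_n:=n^{-3N-1},\qquad\eta_n:=n^{-3N-3}.
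\]
We will find a point of $X_m\cap V'\cap B$ for some $m$.

\smallskip
\emph{Step 1: near $y$ the manifold $X_n$ is almost an $\ell$-stable subspace.} By Lemma \ref{flat}, $d(b^{-n}y,X)=O(n^{-r})$ as $n\to+\infty$. Applying $b^n$ and using \eqref{defr}, we find for large $n$ points $z_n\in X_n\cap B$ with
\[
|z_n|=O(n^{-3N-4})=o(\eta_n).
\]
Set $\widetilde E_n:=T_{z_n}X_n$. The point $\ell z_n$ lies in $X_{n+1}$, and the tangent space there is $\ell\widetilde E_n$. So \eqref{curv} gives
\[
d(\ell\widetilde E_n,\widetilde E_{n+1})=O(n^{-4}).
\]
The function $\tau_\ell$ is bounded and Lipschitz. Therefore the series
\[
\sum_n\bigl(\tau_\ell(\ell\widetilde E_n)-\tau_\ell(\widetilde E_n)\bigr)
\]
has bounded partial sums. Its terms are nonnegative, so they tend to $0$. By Lemma \ref{grass}, every accumulation point of $(\widetilde E_n)$ is $\ell$-stable.

Choose $\ell$-stable subspaces $E_n$ with $d(E_n,\widetilde E_n)\to0$. They split as $E_n=E_n'\oplus E_n''$, with $E_n'\subset V'$ and $E_n''\subset V''$. Since $d(E_n,E_{n+1})\to0$, the dimension of $E_n''$ is eventually a constant $\nu$. By \eqref{curv}, for all large $n$ and all $z\in X_n$ with $|z|<\rho_n$,
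\begin{equation}\label{almost}
d(T_zX_n,E_n)\leq\eps,\qquad d(z,E_n)\leq\eps(|z|+\eta_n).
\end{equation}

Fix $m$ so large that $B$ contains the closed ball of radius $\rho_m$, and that for all $n\geq m$ we have $\dim E_n''=\nu$, the estimates \eqref{almost}, and
\begin{equation}\label{choice}
\begin{gathered}
|z_n|\leq\eta_n,\qquad(\lambda+6\kappa\eps)\eta_n\leq\eta_{n+1},\\
3\kappa\eta_n\leq\frac{\rho_{n+1}}2,\qquad\eta_m+4\kappa\sum_{j\geq m}\eta_j\leq\frac{\rho_m}2 .
\end{gathered}
\end{equation}

\smallskip
\emph{Step 2: a submanifold of $X_m$ which is not contracted.} Set
\[
\Sigma:=\{w\in X_m:\ |w|<\rho_m,\ w-z_m\perp E_m'\}.
\]
By \eqref{almost}, orthogonal projection to $E_m'$ is a submersion on $X_m\cap\{|w|<\rho_m\}$. So $\Sigma$ is a $\nu$-dimensional submanifold without boundary, which is a closed subset of the open ball of radius $\rho_m$ and contains $z_m$.

If $v$ is tangent to $\Sigma$, then $v'\perp E_m$, so $|v'|\leq d(v,E_m)\leq\eps|v|$. Thus $v$ lies in the cone
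\[
\mathcal C:=\{v\in V:|v'|\leq\eps|v|\}.
\]
We have $\ell\mathcal C\subset\mathcal C$, and
\begin{equation}\label{cone}
|\ell^jv|\geq|v''|\geq|v|/2\qquad\text{for } v\in\mathcal C,\ j\geq0 .
\end{equation}

For $n\geq m$ let $\Sigma_n:=\{z\in\ell^{\,n-m}\Sigma:|z|<\rho_n\}$. The function $t\mapsto|\ell^tw|^2$ is convex. So the trajectory from $w\in\Sigma$ to a point of $\Sigma_n$ stays in $B$, where $\ell^t$ agrees with $a^{-t}$. Hence $\Sigma_n\subset X_n$.

Let $P_n$ be the orthogonal projection onto $E_n''$. A vector $v$ tangent to $\Sigma_n$ lies in $\mathcal C$, so
\[
|v-P_nv|\leq|v'|+d(v,E_n)\leq2\eps|v| .
\]
Therefore $|P_nv|\geq|v|/2$, and $P_n:\Sigma_n\to E_n''$ is a local diffeomorphism.

\smallskip
\emph{Step 3: successive corrections.} We construct points $w_n\in\Sigma$, $n\geq m$, with $w_m=z_m$ and
\begin{equation}\label{induction}
|\ell^{\,n-m}w_n|\leq\eta_n,\qquad|w_{n+1}-w_n|\leq4\kappa\eta_n .
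\end{equation}
Suppose $w_m,\dots,w_n$ are given and put $q:=\ell^{\,n+1-m}w_n$. Then $|q|\leq\kappa\eta_n$ and $|q'|\leq\lambda\eta_n$. In particular $q\in\Sigma_{n+1}$.

We lift the segment from $P_{n+1}q$ to $0$ to a path in $\Sigma_{n+1}$ starting at $q$. Any partial lift has length at most $2\kappa\eta_n$, so it stays in $\{|z|\leq3\kappa\eta_n\}$. By \eqref{cone}, the corresponding path in $\Sigma$ has length at most $4\kappa\eta_n$. By \eqref{choice}, the two paths stay in $\{|z|\leq\rho_{n+1}/2\}$ and in $\{|w|\leq\rho_m/2\}$ respectively. So all partial lifts lie in a fixed compact subset of $\Sigma_{n+1}$, and the whole segment lifts.

Write the end point as $\hat q=\ell^{\,n+1-m}w_{n+1}$ with $w_{n+1}\in\Sigma$. Then $|w_{n+1}-w_n|\leq4\kappa\eta_n$. Since the lift is tangent to $\mathcal C$,
\[
|\hat q'|\leq(\lambda+2\kappa\eps)\eta_n .
\]
Since $P_{n+1}\hat q=0$, we have $\hat q''\perp E_{n+1}$, and \eqref{almost} gives
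\[
|\hat q''|\leq d(\hat q,E_{n+1})\leq4\kappa\eps\eta_n .
\]
Thus $|\hat q|\leq\eta_{n+1}$ by \eqref{choice}, which completes the construction.

The sequence $(w_n)$ converges to some $w\in\Sigma$. By \eqref{induction}, $|w_n''|\leq|\ell^{\,n-m}w_n|\leq\eta_n$, so $w\in V'$. Hence $\pi^-(w)=y$. The point $x:=a^mw$ lies in $X$ and satisfies $\pi^-(x)=y$.
\end{proof}

\begin{prop}\label{one}
Let $g\in\GG$ and let $r=r(g)$ satisfy \eqref{defr}. Then every closed $C^r$ submanifold $X\subset Z$ with $gX=X$ is stable under $M\cdot A\cdot u^\R$, and hence under $C_g^0$.
\end{prop}

\begin{proof}
We claim that $Y\subset X$. If not, choose $y\in Y\setminus X$ with $\mub(y)$ maximal. This is possible because $\mub$ takes finitely many values on $F$. By Lemma \ref{shadow}, $y=\pi^-(x)$ for some $x\in X$. Since $x\neq y$, the point $x$ is not in $F$. By \eqref{plus} and \eqref{increase}, $\pi^+(x)$ is a point of $Y$ at which $\mub$ is larger than at $y$. So $\pi^+(x)\in X$. Lemma \ref{forward} now gives $A\cdot x\subset X$, and therefore $y\in X$. This contradiction proves the claim.

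By \eqref{plus} and Lemma \ref{forward}, $X$ is $A$-stable. Hence $bX=X$, and Lemma \ref{flat} applies to every $x\in X$. For fixed $\theta\in M$ and $t\in\R$ we get
\[
d(\theta u^tx,X)\leq Cn^N\,d(\theta k^nu^{t+n}x,X)=O(n^{N-r})\qquad(n\to+\infty).
\]
So $\theta u^tx\in X$. The last assertion follows from \eqref{cyclic}.
\end{proof}

In view of Example \ref{mero}, Theorem \ref{main-0} is a special case of the next statement.

\begin{teo}\label{main}
For every subgroup $\Gamma\subset\GG$ there is an integer $r$ such that every $\Gamma$-stable closed $C^r$ submanifold of $Z$ is $\hG^0$-stable. The stabilizer in $\GG$ of a closed $C^\infty$ submanifold is almost algebraic.
\end{teo}

\begin{proof}
Let $\mathfrak h$ be the span of the Lie algebras of the groups $C_\gamma$, $\gamma\in\Gamma$. It is stable under $\Ad\Gamma$, hence under $\Ad\hG$. So it is the Lie algebra of a normal algebraic subgroup $H$ of $\hG$. Choose $\gamma_1,\dots,\gamma_s\in\Gamma$ such that the Lie algebras of the $C_{\gamma_i}$ span $\mathfrak h$, and set $r:=\max_ir(\gamma_i)$. Let $X$ be a $\Gamma$-stable closed $C^r$ submanifold. The groups $C_{\gamma_i}^0$ generate $H^0$, so $X$ is $H^0$-stable by Proposition \ref{one}.

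Let $\sigma$ be an algebraic representation of $\hG$ with kernel $H$. Every $\gamma\in\Gamma$ has a positive power in $C_\gamma^0\subset H$, so $\sigma(\Gamma)$ is a torsion group. By a theorem of Schur \cite[\S36]{CR}, a torsion group of complex matrices is conjugate to a group of unitary matrices. Hence the topological closure of $\sigma(\Gamma)$ is compact. It is therefore algebraic, and so contains $\sigma(\hG)\cong\hG/H$.

Thus $\Gamma H$ is dense in $\hG$ for the usual topology. Since $H^0$ has finite index in $H$, the closure of $\Gamma H^0$ has finite index in $\hG$, and so contains $\hG^0$. This closure preserves $X$, which proves the first assertion. For the second, take for $\Gamma$ the stabilizer itself.
\end{proof}

\begin{teo}\label{finite}
Let $(Z,\om)$ be a compact connected K\"ahler manifold and let $X\subset Z$ be a closed $C^\infty$ submanifold. Then the group
\[
\{f\in\Aut(Z):\ f^*[\om]=[\om],\ f(X)=X\}
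\]
has finitely many connected components. In particular, if it is infinite, then the real flow of some nonzero holomorphic vector field on $Z$ preserves $X$.
\end{teo}

\begin{proof}
By the Fujiki--Lieberman Theorem it suffices to treat the stabilizer of $X$ in $\mathcal A:=\Aut^0(Z)$. Put $L:=L(Z)$ and consider the adjoint representation $\Ad:\mathcal A\to\GL(\mathfrak l)$. The group $\Ad L$ is algebraic, and $\Ad\mathcal A$ lies in its normalizer $\mathcal N$. The induced holomorphic map from the compact torus $\mathcal A/L$ to the affine group $\mathcal N/\Ad L$ is constant. Hence $\mathcal A=L\cdot Q$, where $Q$ is the centralizer of $L$ in $\mathcal A$.

The group $Q\cap L$ is the center of $L$, so it has finitely many components. The quotient $Q/(Q\cap L)\cong\mathcal A/L$ is compact and connected. Therefore $Q$ has a maximal compact subgroup $S$, and $S$ maps onto this quotient \cite[Ch.~XV, \S3]{Hochschild}. So $L\times S\to\mathcal A$ is surjective. The stabilizer of $X$ in $\mathcal A$ is the image of its stabilizer in $L\times S$, which has finitely many components by Theorem \ref{main}.
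\end{proof}

In the corollaries below, $\Gamma$ is a subgroup of $L$, $X\subset Z$ is a $\Gamma$-stable closed $C^\infty$ submanifold, and $G:=\Gamma\hG^0$. By Theorem \ref{main}, $X$ is $G$-stable.

\begin{cor}\label{orbit}
If a closed $C^\infty$ submanifold $X$ of $\PP^n(\R)$ or $\PP^n(\C)$ is the closure of an orbit of a group $\Gamma$ of projective transformations, then $X$ is semi-algebraic and real analytic.
\end{cor}

\begin{proof}
If $X=\overline{\Gamma\cdot x}$, then $X=\overline{G\cdot x}$. The group $G$ is a union of components of $\hG$, so this set is semi-algebraic. A semi-algebraic $C^\infty$ submanifold is analytic \cite[\S8.1]{BCR}.
\end{proof}

\begin{cor}\label{maps}
Let $L'$ act meromorphically on a compact connected K\"ahler manifold $Z'$. Let $\rho:\Gamma\to L'$ be any homomorphism and $f:X\to Z'$ a $\rho$-equivariant $C^\infty$ map. Assume that only the identity of $L'$ fixes $f(X)$ pointwise. Then $\rho$ extends to a continuous homomorphism $G\to L'$ for which $f$ is equivariant.
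\end{cor}

\begin{proof}
The stabilizer $\Delta\subset L\times L'$ of the graph of $f$ is almost algebraic and contains the graph of $\rho$. By assumption the projection $\Delta\to L$ is injective. Its image is almost algebraic and contains $\Gamma$, hence $G$. The inverse of this projection, followed by the projection to $L'$, is the required extension.
\end{proof}

\begin{cor}\label{factor}
Let $X\to X'$ be a surjective $C^\infty$ submersion whose fibres are permuted by $\Gamma$. Then the induced action of $\Gamma$ on $X'$ extends to a smooth action of $G$, for which the submersion is equivariant.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the diagonal action on $Z\times Z$ and the closed submanifold $X\times_{X'}X$.
\end{proof}

For lattices of higher rank acting on flag manifolds, factor theorems under weaker regularity assumptions are known, see \cite{GS}. We now return to the gradient map.

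\begin{cor}\label{gradient}
Let $L=U^\C$ be as in the introduction, with $U$ semisimple, and assume that $\hG$ is reductive. Then there is $h\in U^\C$ such that $G$ is compatible with respect to $U':=hUh^{-1}$. The class $[\om]$ contains $U'$-invariant K\"ahler forms, and the image $\mup(X)$ under the gradient map of $G$ is the same for all of them.
\end{cor}

\begin{proof}
By Mostow's theorem \cite[1.9]{BHC}, in a faithful real representation the reductive groups $\hG\subset U^\C$ are both stable under transposition for a suitable scalar product. The orthogonal elements of $U^\C$ form a maximal compact subgroup $U'=hUh^{-1}$. With respect to it, $\hG$ and its open subgroup $G$ are compatible. The form $(h^{-1})^*\om$ is $U'$-invariant and cohomologous to $\om$. By \cite{BGH}, the image of a closed $G$-stable set under the gradient map depends only on the class of the invariant K\"ahler form. This applies to $X$.
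\end{proof}

\begin{Example}\label{sharp}
In (1) and (2) we let $\operatorname{PGL}_2(\C)^2$ act on $\PP^1\times\PP^1$.

(1) \emph{The integer $r$ depends on $\Gamma$.} Let $m\geq2$ and let $\varphi$ be a smooth positive nonconstant function of period $1$. Then $x\mapsto x^m\varphi(\log|x|)$ extends to a $C^{m-1}$ map of $\PP^1(\R)$ to itself. Its graph is a closed $C^{m-1}$ curve stable under $g(x,y)=(ex,e^my)$. It is not stable under $C_g^0$, which consists of the maps $(x,y)\mapsto(e^tx,e^{mt}y)$.

(2) \emph{A boundary cannot be allowed.} The closure of $\{(x,e^x):x\in\R\}$ is a compact arc, of class $C^\infty$ up to its end points. It is stable under $g(x,y)=(x+1,ey)$, but not under the hyperbolic part or the unipotent part of $g$.

(3) \emph{The theorem fails for general compact complex manifolds.} If $\Gamma$ is a cocompact lattice in $\operatorname{SL}_2(\C)$, the stabilizer of a point of $\operatorname{SL}_2(\C)/\Gamma$ is infinite and discrete.
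\end{Example}

\end{document}
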